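# A proof of the Alon–Dubiner conjecture, and a new bound for sunflower-free families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that among any $\binom{2n}{n}(m-1)+1$ vectors in $\mathbb Z^n$ there are $m$ whose sum is divisible by $m$. This proves the 1995 conjecture of Alon and Dubiner that $C^nm$ vectors suffice for an absolute constant $C$. The case $m=3$ is the cap set problem. We also prove that a sunflower-free family of subsets of an $n$-set has $O(1.8508^n)$ members, improving the base $1.8898\ldots$ of Naslund and Sawin.

## 1. Introduction

Let $r_3(n)$ be the largest size of a cap set in $\mathbb F_3^n$, and let $c=\lim r_3(n)^{1/n}$. Tyrrell [25], building on Edel's product construction [10], proved $c>2.218$. The current bounds are $2.2292<c<2.7552$, due to Lu [16] and to Ellenberg and Gijswijt [12]. We do not narrow this interval. We settle the order of growth in the general zero-sum problem of which cap sets are one case, and we improve the bound in the companion problem on sunflowers.

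### 1.1 Zero sums

The *Erdős–Ginzburg–Ziv constant* $\mathsf s(\mathbb Z_m^n)$ is the least $N$ such that every sequence of $N$ elements of $\mathbb Z_m^n$ has $m$ terms, with distinct indices, whose sum is zero. Equivalently, any $N$ lattice points in $\mathbb Z^n$ include $m$ whose centroid is a lattice point. The problem of determining it goes back to Harborth [15]. For $m=3$ it is the cap set problem, since $\mathsf s(\mathbb Z_3^n)=2r_3(n)+1$.

It is known that $\mathsf s(\mathbb Z_m)=2m-1$ [13] and $\mathsf s(\mathbb Z_m^2)=4m-3$ [21]. In general $\mathsf s(\mathbb Z_m^n)\ge 2^n(m-1)+1$ [15]. For odd $m$, Edel [11] proved the lower bound $96^{\lfloor n/6\rfloor}(m-1)+1$.

Alon and Dubiner [3] proved that $\mathsf s(\mathbb Z_m^n)\le (Cn\log n)^n m$ for $n\geq 2$. They conjectured that
$$\mathsf s(\mathbb Z_m^n)\le C^n m\qquad\text{for all } m,n,$$
with $C$ an absolute constant.

For a prime $p$, put
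$$\Gamma_p=\min_{0<t\le1}\frac{1+t+\dots+t^{p-1}}{t^{(p-1)/p}} .$$
Taking $t=1/2$ shows that $\Gamma_p<4$. The best previous results towards the conjecture that I know of are the following.

* **Fixed dimension.** Zakharov [26] proved $\mathsf s(\mathbb Z_p^n)\le4^np$ for primes $p$ that are sufficiently large in terms of $n$.
* **Fixed prime $p\ge5$.** After work of Naslund [17] and of Fox and Sauermann [14], Sauermann [22] proved the bound $C_p(\Gamma_p\,p)^{n/2}$. She also showed that $p^{n/2}$ cannot be beaten for a multicoloured version of the problem. Sauermann and Zakharov [23] passed this barrier, proving the bound $D_{p,\varepsilon}(C_\varepsilon p^{\varepsilon})^n$ for each $\varepsilon>0$.
* **Conditionally.** Naslund [17] obtained the conjecture with $C=4$, assuming the unproved "Property D" of extremal sequences.

We prove the conjecture. Let
$$M_p(n)=\#\Big\{\alpha\in\{0,\dots,p-1\}^n:\ |\alpha|\le \tfrac{p-1}{p}\,n\Big\},\qquad |\alpha|=\textstyle\sum_i\alpha_i .$$

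**Theorem 1.** *For all $m\ge2$ and $n\ge1$,*
$$\mathsf s(\mathbb Z_m^n)\le\binom{2n}{n}(m-1)+1 .$$
*More precisely, if $P$ is the largest prime factor of $m$, then*
$$\mathsf s(\mathbb Z_m^n)\le 2M_P(n)(m-1)+1\le 2\,\Gamma_P^{\,n}\,(m-1)+1 .$$

Thus $(\mathsf s(\mathbb Z_m^n)-1)/(m-1)$ lies between $2^n$ and $4^n$ for every $m\geq 2$. The same upper bound holds for every finite abelian group of rank $n$ and exponent $m$, since such a group embeds in $\mathbb Z_m^n$.

For $n=1$ the theorem is the Erdős–Ginzburg–Ziv theorem. For $m=3$ it recovers the Ellenberg–Gijswijt bound, since $\Gamma_3=2.755\ldots$. For $m=5$ it gives a base below $3.38$, where [22] gives about $4.1$. For $n=3$ it gives $\mathsf s(\mathbb Z_m^3)\le20m-19$.

The method also handles longer zero sums. Define $\mathsf s_{kp}(\mathbb Z_p^n)$ as above, but asking for exactly $kp$ terms.

**Theorem 2.** *Let $p$ be prime, $1\le k<p$, and $h=\lfloor k/2\rfloor+1$. Then*
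$$\mathsf s_{kp}(\mathbb Z_p^n)\le 2(k+1)p\binom{n+\lfloor n/h\rfloor}{n}.$$

The base of this exponential in $n$ is $1+O(\log k/k)$. For large $p$, Bitz, Griffith and He [4] proved a lower bound with base $1+\Omega(1/k)$.

### 1.2 Sunflowers

Three distinct sets form a *sunflower* if no element lies in exactly two of them. Naslund and Sawin [18] proved that a sunflower-free family of subsets of $[n]$ has at most $(3/2^{2/3}+o(1))^n$ members, where $3/2^{2/3}=1.8898\ldots$. There are examples of size $1.551^n$ [9].

Ahmadi and Norouzi [1] recently gained a polynomial factor in the upper bound. Bucić, He and Lee [5] proved exponential savings for any number of petals. To my knowledge, the base for three petals has not been improved before.

**Theorem 3.** *Every sunflower-free family of subsets of $[n]$ has $O(1.8508^n)$ members.*

The proof uses a linear-algebraic version of the product construction of [10, 25] to obtain an upper bound.

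Finally, Section 5 disproves Tyrrell's conjecture that the admissible sets $I(m,w)$ used in that construction always exist. All proofs are self-contained, apart from the theorems of Lucas and Ramsey.

## 2. Proof of Theorem 1

The polynomial method readily finds a solution of $x_1+\dots+x_p=0$ in which the $x_i$ are not all equal. The difficulty is to make the indices distinct. We do this by writing one term of the sequence, modulo a nilpotent ideal of the group algebra, as a linear combination of terms in $2p-1$ disjoint ways.

The use of nilpotence in the group algebra goes back to Olson [19]. Petrov [20] formulated the Croot–Lev–Pach method [8] in these terms. The congruence in Lemma 4 is the one used in the counting proof of the Erdős–Ginzburg–Ziv theorem; see [2].

Write $e_s$ for the $s$-th elementary symmetric polynomial. In any commutative ring,
$$e_s(z+u_1,\dots,z+u_R)=\sum_{t=0}^{s}\binom{R-t}{R-s}z^{s-t}\,e_t(u_1,\dots,u_R). \tag{1}$$
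This holds because a given $t$-subset of $[R]$ lies in exactly $\binom{R-t}{s-t}=\binom{R-t}{R-s}$ subsets of size $s$.

**Lemma 4.** *Let $J$ be an ideal of a commutative $\mathbb F_p$-algebra, with $J^p=0$. If $w_1,\dots,w_{2p-1}$ are all congruent to $z$ modulo $J$, then*
$$e_p(w_1,\dots,w_{2p-1})=z^p .$$

*Proof.* Write $w_j=z+u_j$ with $u_j\in J$, and apply (1) with $R=2p-1$ and $s=p$. The coefficient of the $t$-th term is
$$\binom{2p-1-t}{p-1}=\frac{(p+1-t)(p+2-t)\cdots(2p-1-t)}{(p-1)!}.$$
For $t=0$ this is $1$ modulo $p$. For $1\le t\le p-1$ the numerator contains the factor $p$, so the term vanishes. For $t=p$ the term vanishes because $e_p(u_1,\dots,u_{2p-1})\in J^p$. ∎

**Lemma 5.** *Let $v_1,\dots,v_N$ lie in a vector space of dimension at most $M$, where $N\ge(R-1)M+1$. Then there are an index $i_0$ and pairwise disjoint sets $B_1,\dots,B_R\subseteq[N]$ such that $v_{i_0}\in\operatorname{span}\{v_i:i\in B_j\}$ for every $j$.*

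*Proof.* For $j=1,\dots,R-1$ in turn, choose among the unused indices a set $B_j$ that indexes a basis for the span of the unused vectors. This uses at most $(R-1)M$ indices, so some index $i_0$ is never used. It was available at every step, so $v_{i_0}$ lies in each of these spans. Put $B_R=\{i_0\}$. ∎

**Proposition 6.** *For every prime $p$, we have $\mathsf s(\mathbb Z_p^n)\le 2M_p(n)(p-1)+1$.*

*Proof.* Let $\Lambda=\mathbb F_p[\mathbb Z_p^n]$ be the group algebra. It has basis $(X^a)_{a\in\mathbb Z_p^n}$, with $X^aX^b=X^{a+b}$.

Let $g_1,\dots,g_n$ be the standard generators of $\mathbb Z_p^n$, and put $y_i=X^{g_i}-1$. These elements generate $\Lambda$, and $y_i^p=X^{pg_i}-1=0$. Hence the $p^n$ monomials $y^\alpha$ with $\alpha\in\{0,\dots,p-1\}^n$ form a basis of $\Lambda$. Set
$$J=\operatorname{span}\Big\{y^\alpha:\ |\alpha|>\tfrac{p-1}{p}\,n\Big\}.$$
This is an ideal, and $\dim\Lambda/J=M_p(n)$. A product of $p$ of its spanning monomials has degree greater than $(p-1)n$, so it is divisible by some $y_i^p$. Therefore $J^p=0$.

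Let $a_1,\dots,a_N\in\mathbb Z_p^n$, where $N=(2p-2)M_p(n)+1$. Apply Lemma 5, with $R=2p-1$, to the images of $X^{a_1},\dots,X^{a_N}$ in $\Lambda/J$. We obtain an index $i_0$, disjoint sets $B_1,\dots,B_{2p-1}$ and scalars $\lambda_i\in\mathbb F_p$ such that
$$w_j:=\sum_{i\in B_j}\lambda_iX^{a_i}\equiv X^{a_{i_0}}\pmod J\qquad(1\le j\le 2p-1).$$
By Lemma 4, the following identity holds in $\Lambda$ itself:
$$e_p(w_1,\dots,w_{2p-1})=X^{p\,a_{i_0}}=X^0 .$$

The left side expands as a linear combination of basis elements $X^{a_{i_1}+\dots+a_{i_p}}$, in which $i_1,\dots,i_p$ come from $p$ different sets $B_j$. These indices are distinct because the sets are disjoint. The coefficient of $X^0$ is $1$, so at least one such choice has $a_{i_1}+\dots+a_{i_p}=0$. ∎

*Proof of Theorem 1.* We use the standard reduction to primes [13, 15]. Put $C=2M_P(n)$. Since $M_p(n)$ is nondecreasing in $p$, Proposition 6 gives $\mathsf s(\mathbb Z_p^n)\le C(p-1)+1$ for every prime $p\mid m$. It is enough to show that if the bound $\mathsf s(\mathbb Z_q^n)\le C(q-1)+1$ holds for $q=a$ and $q=b$, then it holds for $q=ab$.

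Take $C(ab-1)+1$ vectors in $\mathbb Z^n$. Repeatedly remove $a$ of them whose sum is divisible by $a$. After $C(b-1)$ removals, exactly $C(a-1)+1$ vectors remain. So we can remove $C(b-1)+1$ disjoint groups in all.

Divide the sum of each group by $a$. Some $b$ of the resulting integer vectors have a sum divisible by $b$. The corresponding groups together contain $ab$ vectors whose sum is divisible by $ab$. This proves $\mathsf s(\mathbb Z_m^n)\le 2M_P(n)(m-1)+1$.

It remains to estimate $M_P(n)$. Every $\alpha$ that it counts has $|\alpha|\le n-1$, so
$$2M_P(n)\le2\binom{2n-1}{n}=\binom{2n}{n}.$$
For $0<t\le1$, every such $\alpha$ also satisfies $t^{|\alpha|-(P-1)n/P}\ge1$. Summing this quantity over all of $\{0,\dots,P-1\}^n$ and minimising over $t$ gives $M_P(n)\le\Gamma_P^{\,n}$. ∎

The proof needs all the $w_j$ to represent the *same* element modulo $J$. Nothing guarantees this for unrelated colour classes, which is why the multicoloured barrier of [22] does not apply.

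## 3. Proof of Theorem 2

Keep $\Lambda$ and the $y_i$ as above, and now let
$$J=\operatorname{span}\{y^\alpha:|\alpha|>n/h\}.$$
Then $J^{hp}=0$, and $\dim\Lambda/J\le M:=\binom{n+\lfloor n/h\rfloor}{n}$.

**Claim.** *A sequence of $(k+1)pM$ elements of $\mathbb Z_p^n$ has a zero-sum subsequence of length $jp$ for all but at most $h-1$ values $j\in\{0,\dots,k\}$.*

*Proof.* Apply Lemma 5 with $R=kp+p-1$. Translating the sequence does not change sums whose length is divisible by $p$, so we may assume $a_{i_0}=0$. We obtain elements $w_1,\dots,w_R$ of the form $w_\nu=1+u_\nu$ with $u_\nu\in J$. They are linear combinations of the $X^{a_i}$ over disjoint sets of indices.

Apply (1) with $s=jp$, noting that $R-jp=(k-j)p+(p-1)$. By Lucas's theorem, $\binom{R-t}{R-jp}$ vanishes modulo $p$ unless $p\mid t$. For $t=ip$ it is congruent to
$$\binom{k-i}{k-j}=\binom kj\binom ji\Big/\binom ki .$$
The division is valid modulo $p$ because $k<p$.

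Let $c_i$ be the coefficient of $X^0$ in $e_{ip}(u_1,\dots,u_R)$. Then $c_0=1$, and $c_i=0$ for $i\ge h$. Hence the coefficient of $X^0$ in $e_{jp}(w_1,\dots,w_R)$ is $\binom kj Q(j)$, where
$$Q(x)=\sum_{i=0}^{h-1}c_i\binom xi\Big/\binom ki\ \in\ \mathbb F_p[x].$$
Since $Q(0)=1$ and $\deg Q\le h-1$, this coefficient is nonzero for all but at most $h-1$ values of $j\in\{0,\dots,k\}$. Whenever it is nonzero, expanding as in Proposition 6 gives a zero-sum subsequence of length $jp$. ∎

Now split a sequence of length $2(k+1)pM$ into two halves. Since $2(h-1)\le k$, the claim gives a $j\in\{0,\dots,k\}$ such that the first half has a zero-sum subsequence of length $jp$ and the second has one of length $(k-j)p$. Their union has length $kp$. This proves Theorem 2. ∎

## 4. Proof of Theorem 3

Let $\mathcal A$ be a sunflower-free family of subsets of $[N]$, all of size $N-r$. We will use the following property:

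> $(*)$ If $A,B,C\in\mathcal A$ and no element lies in exactly two terms of the triple $(A,B,C)$, then $A=B=C$.

Indeed, two of the sets must coincide, say $A=B$. Then $A\subseteq C$, and the sizes are equal.

To motivate the construction, note that by $(*)$ the vectors of $\mathbb F_3^N$ whose zero set lies in $\mathcal A$ form a cap set. This is a basic case of the generalised product construction; see [10] and [16, §2]. It gives $|\mathcal A|2^r\le c^N$. The averaging step at the end of this section turns this into $|\mathcal A|\le((1+c)/2)^N$, and $(1+c)/2<1.878$.

We do better by replacing the equation $x+y+z=0$ with a Coppersmith–Winograd tensor [7], written in a suitable basis. Replacing a symbol by a block of symbols in a rank bound is in the spirit of the fractional Haemers bound [6].

Put
$$\theta=\frac{10009}{2304},\qquad v=\Big(\frac{243}{4}\Big)^{1/3}.$$

**Lemma 7.** *If $3\mid r$, then $|\mathcal A|\,v^r\le3(r+1)\,\theta^N$.*

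*Proof.* **Step 1: a tensor on five symbols.** Let $\Sigma=\{-4,0,1,2,3\}$, and let $\delta_a:\Sigma\to\mathbb Q$ be the indicator of $a$. Define
$$\ell=\delta_0+\delta_{-4},\qquad g=\delta_0-2\delta_{-4},\qquad B(a,b)=\sum_{j=1}^3\delta_j(a)\delta_{4-j}(b),$$
and
$$\begin{aligned}T(a,b,d)={}&g(a)\ell(b)\ell(d)+\ell(a)g(b)\ell(d)+\ell(a)\ell(b)g(d)\\&+\ell(a)B(b,d)+\ell(b)B(a,d)+\ell(d)B(a,b).\end{aligned}$$
On $\{0,-4\}^3$ we have $T=g(a)+g(b)+g(d)$. Elsewhere only the second line contributes. So, up to order, $T$ is nonzero exactly on the triples
$$(0,0,0),\quad(0,-4,-4),\quad(-4,-4,-4),\quad(0,j,4-j),\quad(-4,j,4-j),$$
where $j\in\{1,2,3\}$. None of these has exactly two zeros.

**Step 2: the words.** Let $\Omega\subseteq\Sigma^N$ consist of the words whose zero set lies in $\mathcal A$ and which have exactly $r/3$ letters equal to $-4$. The standard estimate $\binom r{r/3}\ge(27/4)^{r/3}/(r+1)$ gives
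$$|\Omega|=|\mathcal A|\binom r{r/3}3^{2r/3}\ge\frac{|\mathcal A|\,v^r}{r+1}. \tag{2}$$

Put $T_N(\omega,\omega',\omega'')=\prod_iT(\omega_i,\omega_i',\omega_i'')$, and let $E\subseteq\Omega^3$ be the support of $T_N$ on $\Omega^3$.

By $(*)$, the three words of a triple in $E$ have the same zero set. Each of the other $r$ columns contains at least one $-4$. The three words contain exactly $r$ such letters in total, so each of these columns contains exactly one. Thus $E$ consists precisely of the triples in $\Omega^3$ in which every column is $(0,0,0)$ or a permutation of some $(-4,j,4-j)$.

This description has two consequences.

* **(a)** Every triple in $E$ satisfies $\omega+\omega'+\omega''=0$ in $\mathbb Z^N$.
* **(b)** In each of the three positions, every word of $\Omega$ occurs in exactly $\binom{2r/3}{r/3}3^{r/3}$ triples of $E$.

**Step 3: counting monomials.** Give $\ell$ degree $0$, give $\delta_1,\delta_2,\delta_3$ degree $1$, and give $g$ degree $2$. A *monomial* is a function $\omega\mapsto\prod_i\varphi_i(\omega_i)$ in which each $\varphi_i$ is one of these five functions. Its degree is the sum of the degrees of the $\varphi_i$.

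Let $M$ be the number of monomials of degree at most $2N/3$. With $\rho=27/64$,
$$M\le\rho^{-2N/3}(1+3\rho+\rho^2)^N=\theta^N. \tag{3}$$
Let $U$ be the space of functions $f:\Omega\to\mathbb Q$ such that $\sum_{\omega\in\Omega} f(\omega)\varphi(\omega)=0$ for each of these $M$ monomials $\varphi$. Then $\dim U\ge|\Omega|-M$.

Every term of $T$ has total degree $2$. So $T_N$ is a sum of products $\varphi(\omega)\varphi'(\omega')\varphi''(\omega'')$ of monomials whose degrees add up to $2N$. In each product, one factor has degree at most $2N/3$. Therefore
$$\sum_{(\eta,\eta',\eta'')\in E}T_N(\eta,\eta',\eta'')\,f(\eta)f'(\eta')f''(\eta'')=0\qquad\text{for all }f,f',f''\in U. \tag{4}$$

**Step 4: leading words.** This step is the argument of Sawin and Tao [24]. The *leading word* of a nonzero $f\in U$ is the lexicographically largest word in its support. By Gaussian elimination, the set $L$ of leading words has size $\dim U$. Hence $|\Omega\setminus L|\le M$.

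Suppose that $|\Omega|>3M$. By (b), each word of a uniformly random triple in $E$ lies outside $L$ with probability less than $1/3$. So some $(\omega,\omega',\omega'')\in E$ lies in $L^3$. Choose $f,f',f''\in U$ with these leading words.

A nonzero term of (4) must have $\eta\le\omega$, $\eta'\le\omega'$ and $\eta''\le\omega''$. Both triples sum to zero by (a), and lexicographic order is compatible with addition. So all three inequalities are equalities. Thus (4) has exactly one nonzero term, a contradiction.

Hence $|\Omega|\le3M$, and the lemma follows from (2) and (3). ∎

*Proof of Theorem 3.* First let $\mathcal A$ be as above, with $3\mid r$. For $K\subseteq[N]$, consider
$$\mathcal A_K=\{A\setminus K:\ K\subseteq A\in\mathcal A\}.$$
This is a sunflower-free family on $[N]\setminus K$, and its members still have complements of size $r$. By Lemma 7,
$$|\mathcal A_K|\,v^r\le3(r+1)\,\theta^{N-|K|}.$$
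Multiply by $(v-1)^{|K|}$ and sum over all $K$. Since $\sum_{K\subseteq A}(v-1)^{|K|}=v^{N-r}$ for each $A\in\mathcal A$, we obtain
$$|\mathcal A|\,v^N\le3(r+1)(\theta+v-1)^N .$$
So $|\mathcal A|\le3(N+1)\mu^N$, where
$$\mu=1+\frac{\theta-1}{v}<1+\frac{3.3442}{3.931}<1.85073 .$$

Now split an arbitrary sunflower-free family on $[n]$ into $n+1$ layers by size. For each layer, add at most two unused points to the ground set so that $3\mid r$. The whole family then has at most $3(n+1)(n+3)\mu^{n+2}=O(1.8508^n)$ members. ∎

## 5. Tyrrell's conjecture on admissible sets

In the notation of [25], an $I(m,w)$ is a subset of $\{0,1,2\}^m$ consisting of exactly one vector with each support of size $w$, subject to one condition. Any three distinct members must have a *good* coordinate, where their entries form one of the multisets $\{0,1,2\}$, $\{0,0,1\}$ or $\{0,0,2\}$.

Tyrrell [25, Conjecture 4.3] conjectured that an $I(m,w)$ exists for all $m>w>0$. This would imply $c\ge124^{1/6}=2.233\ldots$.

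**Proposition 8.** *For all sufficiently large $m$, there is no $I(m,m-2)$.*

*Proof.* Suppose one exists, and let $s_{ij}$ be its member with zeros at $i$ and $j$. Colour each triple $i<j<k$ by
$$\big(s_{jk}(i),\,s_{ik}(j),\,s_{ij}(k)\big)\in\{1,2\}^3 .$$
By Ramsey's theorem there are six coordinates all of whose triples have the same colour $(\alpha,\beta,\gamma)$. Call them $1,\dots,6$ in increasing order. A good coordinate must contain a zero, so we list only the columns that do.

* For $s_{12},s_{13},s_{14}$ the columns are $(0,0,0)$, $(0,\beta,\beta)$, $(\gamma,0,\beta)$ and $(\gamma,\gamma,0)$. Hence $\beta\ne\gamma$.
* For $s_{14},s_{24},s_{34}$ they are $(0,\alpha,\alpha)$, $(\beta,0,\alpha)$, $(\beta,\beta,0)$ and $(0,0,0)$. Hence $\alpha\ne\beta$.
* For $s_{12},s_{34},s_{56}$ they are $(0,\alpha,\alpha)$, $(\gamma,0,\alpha)$ and $(\gamma,\gamma,0)$. Hence $\alpha\ne\gamma$.

This is impossible for $\alpha,\beta,\gamma\in\{1,2\}$. ∎

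Proposition 8 refutes the existence conjecture only. It does not decide whether $c\ge124^{1/6}$.
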